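# Square-summable isoperimetric inequalities for Poincaré duality groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Poincaré duality group of dimension $n\ge3$ is amenable or satisfies a linear isoperimetric inequality for all $p$-summable $(n-1)$-cycles, for every $1\le p\le2$. In particular its first $\ell^2$-Betti number vanishes, which is the degree one case of the Singer conjecture in every dimension. We also prove that $3$-dimensional Poincaré duality groups have zero in the spectrum, and hence never have property (T).

## 1. Introduction

Kielak and Kropholler [KK] showed that a non-amenable oriented Poincaré duality group of dimension $n$ satisfies a linear homological isoperimetric inequality in dimension $n-1$. Duality turns a finite $(n-1)$-cycle into the gradient of a finitely supported function, to which Følner's criterion applies. An infinite summable cycle is also a gradient, but of a function that need not have a limit at infinity. For hyperbolic surface groups this destroys the inequality. We show that it survives in all higher dimensions.

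**Theorem 1.1.** *Let $G$ be a Poincaré duality group of dimension $n\ge3$ over $\mathbb Z$, orientable or not, and let $1\le p\le2$. Exactly one of the following holds.*

1. *$G$ is amenable.*
2. *There is $\kappa$ such that every $p$-summable $(n-1)$-cycle $\gamma$ bounds a $p$-summable $n$-chain $c$ with $\|c\|_p\le\kappa\|\gamma\|_p$.*

The theorem comes from a statement that needs much less than duality.

**Theorem 1.2.** *Let $R$ be any non-zero ring, and let $G$ be an infinite group of type $\mathrm{FP}_3$ over $R$ with $H^1(G;RG)=H^2(G;RG)=0$. Then $b_1^{(2)}(G)=0$.*

**Corollary 1.3.** *If $G$ is a Poincaré duality group of dimension $n\ge3$ over $\mathbb Z$, then $b_1^{(2)}(G)=b_{n-1}^{(2)}(G)=0$. In particular this holds for the fundamental group of every closed aspherical manifold of dimension at least $3$.*

The Singer conjecture predicts that the $\ell^2$-Betti numbers of a closed aspherical manifold vanish outside the middle dimension. It holds for $3$-manifolds by geometrisation and work of Lott and Lück, and under suitable curvature pinching; see [Lü, Chapter 11]. Davis and Okun [DO] treated degree one for right-angled Coxeter groups. In early 2026 the degree one case was recorded as open even in negative curvature [DHT].

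The closest result is a recent preprint of OpenAI [O], which announces the conjecture for finite aspherical Poincaré complexes of dimension four. We know that work only from its abstract. We do not use it, and we claim no priority for that case. Corollary 1.3 covers every $n\ge3$ and does not require finite presentability.

For a closed real hyperbolic $n$-manifold group, statement (2) fails when $p>n-1$ [P]. Thus $n\ge3$ is necessary, and the range of $p$ is optimal for $n=3$. For $n\ge4$ one may hope for the range $p\le n-1$; we do not prove this.

In dimension $3$ we obtain a further result.

**Theorem 1.4.** *If $G$ is a Poincaré duality group of dimension $3$ over $\mathbb Z$, then zero lies in the spectrum of its Laplacian on square-summable $1$-cochains. In particular, $G$ does not have property (T).*

Rudd [R] excluded property (T) for residually finite such groups, building on Bader–Sauer [BS] and Kielak–Nowak [KN].

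To prove Theorem 1.2, we use a harmonic function of finite energy to compactify $G$ by a boundary on which $G$ is a convergence group. We show that this boundary has countably many cut points, and then that almost every level of the function supplies one. The first step rests on the classical length–area method. The treatment of cut points is inspired by Bestvina–Mess [BM] and Bowditch [B2]. Proposition 4.2 is a relative of Kneser–Haken finiteness, as used by Dunwoody [D].

## 2. Homological isoperimetric inequalities

**Definition 2.1.** Let $C_\bullet$ be a resolution of $\mathbb Z$ by finitely generated free $\mathbb ZG$-modules with chosen bases. The *$p$-summable chains* are the elements of $\ell^p(G)\otimes_{\mathbb ZG}C_\bullet$.

By the open mapping theorem, statement (2) of Theorem 1.1 is equivalent to $H_{n-1}(G;\ell^pG)=0$. So it does not depend on the resolution.

A function $v$ on a Cayley graph has *finite energy* if its gradient $\delta v$ is square-summable. For finitely generated $G$, we have $b_1^{(2)}(G)=0$ if and only if every harmonic function of finite energy is constant [BV].

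**Lemma 2.2.** *Let $G$ be infinite and finitely generated, with $b_1^{(2)}(G)=0$, and let $1\le p\le2$. Then $H^1(G;\ell^pG)=0$ if and only if $G$ is non-amenable.*

*Proof.* The group $H^1(G;\ell^pG)$ is the space of $p$-summable gradients modulo $\delta\ell^p(G)$. Non-amenability is equivalent to an inequality $\|f\|_p\le C\|\delta f\|_p$ for finitely supported $f$. If it fails, then $\delta\ell^p(G)$ is not closed, and the cohomology is non-zero.

Suppose that it holds, and let $\delta v\in\ell^p\subseteq\ell^2$. As $\delta\ell^2(G)$ is closed, $v$ is the sum of a square-summable function and a harmonic function of finite energy. The latter is constant, so we may assume that $v$ tends to $0$ at infinity. Applying the inequality to $\operatorname{sign}(v)(|v|-t)_+$ and letting $t\to0$ gives $v\in\ell^p(G)$. ∎

Until the end of the proof of Theorem 1.2, $G$ and $R$ are as in that theorem. Let $X$ be a simplicial Cayley graph of $G$, with a triangle attached along every $3$-cycle. Write $|g|$ for word length and $B_r$ for the ball of radius $r$ about $1$.

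For a large enough generating set, $H_1(X;R)=0$. The chain complex of $X$ then begins a resolution by finitely generated free modules (use ordered simplices if $G$ has torsion). Our hypotheses give the following facts about $R$-valued cochains.

- **(X1)** Every $1$-cocycle is $\delta\phi$ for some function $\phi$. If the cocycle is finitely supported, then $\phi$ can be chosen finitely supported.
- **(X2)** Every finitely supported $2$-cochain that vanishes on all $2$-cycles has a finitely supported primitive.
- **(X3)** For some $D$, the $2$-cycles are generated by cycles of diameter at most $D$.

A *line* is a proper bi-infinite edge path. By (X1), a finitely supported $1$-cocycle sums to zero along every line.

Two triangles are *close* if their distance is at most $D$. A set of triangles splits into *clusters*, the classes of the equivalence relation generated by closeness. By (X2) and (X3), the restriction of a finitely supported coboundary to any cluster of its support has a finitely supported primitive.

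The *wall* $\partial A$ of $A\subseteq G$ is the graph formed by the edges with exactly one endpoint in $A$. If it is finite, then $A$ is finite or cofinite, by (X1). For a subgraph $E\subseteq\partial A$, let $[E]$ be the restriction of $\delta1_A$ to $E$. A triangle contains zero or two edges of a wall, which gives one more fact.

- **(X4)** Delete from $\partial A$ the edges meeting a set $F$, and let $E$ be a component of what remains. Then $\delta[E]$ is supported on triangles meeting $F$.

## 3. A compactification

In Sections 3 and 4 we assume, for a contradiction, that $G$ carries a non-constant harmonic function of finite energy.

**Lemma 3.1.** *There is a function $u\colon G\to[0,1]$ of finite energy such that $u^{-1}(0)$ and $u^{-1}(1)$ are infinite, and the wall $\Sigma_s=\partial\{u>s\}$ is connected for all but countably many $s\in(0,1)$.*

*Proof.* Rescale the harmonic function to take the values $0$ and $1$ at vertices $x_0$ and $x_1$, and truncate it to $f\colon G\to[0,1]$. By the maximum principle, $x_i$ lies in an infinite connected set on which $f=i$.

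Let $f'(x)$ be the supremum, over paths from $x$ to $x_1$, of the minimum of $f$ on the path. Let $u(x)$ be the infimum, over paths from $x$ to $x_0$, of the maximum of $f'$. Then $|\delta u|\le|\delta f'|\le|\delta f|$, and $u=i$ on the two infinite sets.

Suppose that $s$ is not a value of $f'$ or $u$. The set $\{f'>s\}$ is connected, and $\{u<s\}$ is one component of its complement. Hence both $\{u<s\}$ and $\{u>s\}$ are connected. For a component $E$ of $\Sigma_s$, (X4) and (X1) give $[E]=\delta\phi$. The function $\phi$ is constant on each of the two sides, so $E=\Sigma_s$. ∎

Fix a path $\pi_0$ from $x_0$ to $x_1$; every $\Sigma_s$ contains one of its edges. Write $gu(x)=u(g^{-1}x)$. For a square-summable function $\lambda\ge0$ on the edges,

$$\int_0^1\sum_{e\in g\Sigma_s}\lambda(e)\,ds=\sum_e|\delta(gu)(e)|\,\lambda(e).\tag{3.1}$$

The right-hand side is finite, and tends to $0$ as $g\to\infty$.

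Choose summable weights $c_g>0$ and put

$$d_0(x,y)=\sum_{g\in G}c_g\big(|gu(x)-gu(y)|+|1_g(x)-1_g(y)|\big).$$

This metric is totally bounded, and the $d_0$-lengths of the edges are square-summable. By (3.1), for almost every $s$ all the walls $g\Sigma_s$ are connected and of finite $d_0$-length. We call such $s$ *generic*. Deleting from a generic wall the edges meeting a large ball leaves finitely many components, each of small length.

Let $d(x,y)$ be the infimum of the $d_0$-diameters of paths from $x$ to $y$. Let $\overline G=G\sqcup Z$ be the completion of $(G,d)$. Distances and diameters refer to $d$ unless stated otherwise. We record some immediate properties.

- Each vertex $x$ is at distance at least $c_x$ from every other point.
- The function $u$ extends continuously to $\overline G$, and $G$ acts by homeomorphisms.
- A connected subgraph has diameter at most its $d_0$-diameter.
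- Two points at distance less than $\varepsilon$ are joined by a path, ray or line of diameter less than $\varepsilon$.

**Lemma 3.2.** *The space $\overline G$ is compact.*

*Proof.* Otherwise there are vertices $x_i$ at pairwise distance at least some $\varepsilon>0$. We may assume that they converge to a point $z$ of the $d_0$-completion. Take $\alpha<\min(\varepsilon/8,c_1/2)$. For large $i$, follow a path from $x_i$ to $1$, stopping just before it first leaves the $d_0$-ball of radius $\alpha$ about $z$. Call the resulting path $\pi_i$.

These paths are pairwise disjoint, so they leave every finite set. Their endpoints are therefore eventually at $d_0$-distance at least $\alpha/2$ from $z$. Hence, along a subsequence, the values of one fixed translate $gu$ at the endpoints stay away from $gu(z)$. It follows that infinitely many $\pi_i$ cross a single generic wall $g\Sigma_s$.

Outside a large ball, this wall has finitely many components, each of length less than $\alpha$. Two of the paths meet the same component. This gives $d(x_i,x_j)\le5\alpha<\varepsilon$, a contradiction. ∎

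For $x\in G$, write $d_x(y,z)=d(x^{-1}y,x^{-1}z)$.

**Proposition 3.3.** *There is a non-increasing function $\rho$, tending to $0$, such that whenever $|x^{-1}y|\ge r$, every $z\in\overline G$ satisfies*

$$d_x(z,y)\le\rho(r)\quad\text{or}\quad d_y(z,x)\le\rho(r).$$

*Proof.* Otherwise there are $g_i\to\infty$ and $z_i\in G$ with both $d(z_i,g_i^{-1})$ and $d(g_iz_i,g_i)$ bounded below. We may assume that $g_i^{-1}\to\xi$ and $z_i\to\zeta\ne\xi$. For large $i$, the vertices $z_i$ and $1$ lie in one connected subgraph $C$ at positive distance from $\xi$: join the $z_i$ to a fixed vertex near $\zeta$ by small paths, and join that vertex to $1$.

Fix $h\in G$. The wall $g_i^{-1}h\Sigma_s$ meets $g_i^{-1}h\pi_0$, which converges to $\xi$. If this wall is connected and also meets $C$, then its length is bounded below. By (3.1), the measure of the set of such $s$ tends to $0$. So the oscillation of $hu$ on $g_iC$ tends to $0$.

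The sets $g_iC$ also leave every finite set. Hence $\operatorname{diam}(g_iC)\to0$, a contradiction. ∎

Thus $G$ is a convergence group on $\overline G$, with limit set $Z$. The set $Z$ is infinite, since the walls $\Sigma_s$ are infinite and so $u$ takes every value of $(0,1)$ on $Z$. We use two standard facts [T, Section 2], [B1]:

- Every $G$-orbit in $Z$ is infinite.
- An infinite subgroup fixing a point of $Z$ either is virtually cyclic or accumulates only at that point.

Applying Proposition 3.3 first to $w$ and then to $z$ shows that

$$|x^{-1}y|\ge r,\quad d_x(y,w)>\rho(r),\quad d_y(z,w)>2\rho(r)\quad\Longrightarrow\quad d_x(z,y)\le\rho(r).\tag{3.2}$$

Put $\varepsilon_j=2^{-j}$ for $j\ge1$. Given radii $r_j\ge1$ and a point $w\in Z$, draw an *arrow of level $j$* from $x\in G$ to $y\in G$ whenever $|x^{-1}y|\ge r_j$ and $d_x(y,w)\ge\varepsilon_j$.

**Lemma 3.4.** *There are constants $\varphi_j>0$ such that, whenever each $r_j$ is large enough, the following hold for every $w\in Z$.*

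1. *If $y$ is reached from $x$ by a possibly empty sequence of arrows of level at most $j$, then $d_x(y,w)\ge\varphi_j$.*
2. *There is no directed cycle of arrows.*

*Proof.* For $\alpha,\beta>0$ there is $\varphi(\alpha,\beta)>0$ such that $d_x(y,w)\ge\alpha$ and $d_y(z,w)\ge\beta$ imply $d_x(z,w)\ge\varphi(\alpha,\beta)$. For large $|x^{-1}y|$ this follows from (3.2). The remaining cases follow from the uniform continuity of finitely many elements of $G$.

Set $\varphi_0=c_1$ and $\varphi_j=\min\{\varphi_{j-1},\varphi(\varphi_{j-1},\varepsilon_j/2)\}$. Require $2\rho(r_j)<\min(\varphi_j,\varepsilon_j)$.

We prove (1) by induction on $j$ and then on the number of arrows. The empty sequence is covered by the choice of $\varphi_0$. We may therefore assume that an arrow of level $j$ occurs; let the first one go from $x'$ to $y'$. By induction, $d_x(x',w)\ge\varphi_{j-1}$ and $d_{y'}(y,w)\ge\varphi_j$. Now (3.2) gives

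$$d_{x'}(y,y')\le\rho(r_j).$$

Hence $d_{x'}(y,w)\ge\varepsilon_j/2$, and so $d_x(y,w)\ge\varphi_j$.

For (2), start a cycle with an arrow of largest level, from $x'$ to $y'$. The displayed inequality with $y=x'$ contradicts $d_{x'}(x',y')\ge c_1$. ∎

**Lemma 3.5.** *Let $P$ be a finitely generated subgroup fixing $q\in Z$, and let $F\subseteq G$ be finite. For every $\varepsilon>0$ there is $r$ such that every path that lies in some set $gPF$ and avoids $B_r$ has diameter less than $\varepsilon$.*

*Proof.* The family of sets $gPF$ is $G$-invariant. So it suffices to show that the oscillation of $u$ on such a path $\pi$ tends uniformly to $0$ as $r\to\infty$. This is clear for finite $P$.

Suppose that $P$ is transient. Then it accumulates only at $q$. Let $\theta$ be a square-summable unit flow from $1$ to infinity in a Cayley graph of $P$. For $x\in G$, the function $f_x(h)=u(xh)-u(xq)$ on $P$ tends to $0$ at infinity, and its energy is bounded independently of $x$. Approximating it by finitely supported truncations gives $|f_x(1)|=|\langle\delta f_x,\theta\rangle|$.

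As $x\to\infty$, the gradients $\delta f_x$ tend weakly to $0$. Thus $u(x)-u(xq)\to0$. Since $xq$ is constant for $x\in gP$, the claim follows.

Now suppose that $P$ is infinite and recurrent. By Varopoulos's theorem [W, Theorem 3.24], it is virtually $\mathbb Z$ or $\mathbb Z^2$. Enlarging $F$, we may take $P$ free abelian. Choose $1\ne t\in P$ and set

$$v=\frac1m\sum_{i=1}^m(gt^ig^{-1})u.$$

The inner product of $\delta u$ with $\delta(hu)$ tends to $0$ as $h\to\infty$. Hence $\|\delta v\|_2\to0$ as $m\to\infty$, uniformly in $g$.

Fix a large $m$. As $P$ is abelian, $v(x)$ for $x\in gPF$ is an average of values of $u$ at bounded word distance from $x$. So $v-u$ is small on $\pi$ when $r$ is large. Also, $v$ is nearly constant on $\pi_0$.

Let $J$ be the interval spanned by $u(\pi)$. For almost every $s\in J$, the connected wall $\Sigma_s$ meets both $\pi$ and $\pi_0$. Therefore $v$ varies along it by at least $|s-v(x_0)|$, up to a small error. Integrating and using (3.1) with $\lambda=|\delta v|$, we find that $|J|^2/4$ is at most $\|\delta u\|_2\|\delta v\|_2$ plus a small error. Thus $|J|$ is small. ∎

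## 4. Cut points

The *frontier* $\operatorname{Fr}A\subseteq Z$ of $A\subseteq G$ is the set of accumulation points of $\partial A$. Nearby points are joined by small paths, so $1_A$ is constant near each point of $Z\smallsetminus\operatorname{Fr}A$. Accordingly, we say that such a point lies *inside* or *outside* $A$.

A set $B$ is *pointed at $q$* if $\operatorname{Fr}B\subseteq\{q\}$. It is *essential* if, in addition, $Z\smallsetminus\{q\}$ has points both inside and outside $B$. In that case we call $q$ a *cut point*.

Fix distinct points $o_1,o_2,o_3\in Z$, choosing them to be cut points if any cut point exists. Fix ultrafilters $\omega_i$ on $G$ converging to $o_i$. Say that $go_i$ *votes for* $A$ if $A\in g\omega_i$. When $go_i\notin\operatorname{Fr}A$, this just means that it lies inside $A$. Define

$$A^*=\{g\in G:\text{at least two of }go_1,go_2,go_3\text{ vote for }A\}.$$

This operation commutes with translations and with taking complements. By Proposition 3.3, for large $|g|$ at least two of the points $go_i$ are within $\rho(|g|)$ of $g$.

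**Lemma 4.1.**

1. *The sets $A$ and $A^*$ agree near every point of $Z\smallsetminus\operatorname{Fr}A$. In particular, $\operatorname{Fr}A^*\subseteq\operatorname{Fr}A$.*
2. *If $B$ is pointed and $\partial B^*\ne\emptyset$, then $B$ is essential.*
3. *Let $B$ and $C$ be pointed at distinct points $q$ and $q'$. Then $\partial B^*\cap\partial C^*$ is finite. If $q'$ is outside $B$ and $q$ is outside $C$, then $B^*\cap C^*=\emptyset$.*

*Proof.* Part (1) follows from the remark before the lemma. For (2), each majority includes a vote from a point other than the one at which $B$ is pointed.

The first claim of (3) follows from (1). Under the further assumption, $B\cap C$ has a finite wall and is not cofinite, so it is finite. Since any two majorities share a vote, $B^*\cap C^*$ is empty. ∎

A *half-space* is a set $B^*$ with $B$ essential. Its *label* is the corresponding cut point. By Lemma 4.1(3), half-spaces $U,V$ with different labels are *nested*: one of the four intersections of $U$ or its complement with $V$ or its complement is empty.

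**Proposition 4.2.** *The half-spaces whose walls contain a given edge have only finitely many labels.*

*Proof.* Call a pair $(S,T)$ of non-empty sets of vertices *rich* if $S\cup T$ has word diameter at most $D+2$, and half-spaces with at least four different labels contain $S$ and miss $T$. For one rich pair in each $G$-orbit choose four such half-spaces with distinct labels, and translate them to the other pairs. We call these the *markers* of the pair.

The markers of a pair are totally ordered by inclusion. There are finitely many orbits of rich pairs. So for some $N$, at most $N$ triangles contain an edge common to the walls of two given markers of one pair.

Suppose that the proposition fails for an edge $xy$. Passing to a monotone sequence, and exchanging $x$ and $y$ if necessary, we find half-spaces $A_1\subset A_2\subset\cdots$ with distinct labels, each containing $x$ and missing $y$.

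Fix $k$, and put

$$l=k+3N+6,\qquad A=A_k,\qquad B=G\smallsetminus A_l.$$

The set $K=\partial A\cap\partial B$ of edges from $A$ to $B$ is finite. The cochain $\delta[K]$ is supported exactly on the triangles with one vertex $a\in A$, one vertex $b\in B$, and one vertex $m$ in neither.

**Step 1: every cluster of the support of $\delta[K]$ has at most $N$ triangles.**

Suppose not. Choose distinct triangles $\tau_i=(a_i,m_i,b_i)$, for $0\le i\le N$, such that each $\tau_i$ with $i\ge1$ is close to an earlier triangle $\tau_{i'}$. Let $t_i$ be the least index with $m_i\in A_{t_i}$.

Suppose that $\tau_i$ and $\tau_j$ are close and $t_j\ge t_i+4$. Then $(\{a_i,m_i\},\{m_j,b_i\})$ is rich. At least two of its markers have labels different from those of $A$ and $B$. For such a marker $U$, nestedness and the positions of these four vertices force $A\subseteq U$ and $U\cap B=\emptyset$. So $K$ lies in the walls of two markers. This bounds the support of $\delta[K]$ by $N$ triangles, a contradiction.

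Hence any two of the $t_i$ differ by at most $3N$. Therefore either all $t_i\ge k+4$, or all $t_i\le l-3$. The cases are symmetric under taking complements, so assume the first.

For $i\ge1$, the pair $(\{a_i,a_{i'}\},\{m_i,b_i\})$ is then rich, as $A_k,\dots,A_{k+3}$ show. Choose three of its markers $U_i^1\subset U_i^2\subset U_i^3$ whose labels differ from that of $B$. Each contains $a_i$ and misses $m_i$ and $b_i$. By nestedness, each is disjoint from $B$.

We claim that, for every $i\ge1$, some $U_j^2$ contains $a_0,\dots,a_i$. This is clear for $i=1$. Suppose that $U=U_j^2$ contains $a_0,\dots,a_{i-1}$. One of $U_i^1,U_i^2$, say $V$, has a label different from that of $U$. Both $U$ and $V$ contain $a_{i'}$ and miss $B$, so one contains the other. If $V\subseteq U$, then $a_i\in U$. Otherwise $U\subseteq U_i^2$. This proves the claim.

For $i=N$, we obtain markers $U_j^2\subset U_j^3$ whose walls contain every edge $a_ib_i$. This contradicts the choice of $N$.

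**Step 2: the contradiction.**

The set $A_1$ contains all vertices near some $\zeta_+\in Z$. We next find $\zeta_-\in Z$ with a fixed neighbourhood missed by every $A_k$.

Write $A_k=B_k^*$. Passing to a subsequence, one fixed point $yo_i$ lies outside every $B_k$ and is not the label of any $A_k$. This point is a cut point; let $C$ be an essential set pointed at it. After passing to a further subsequence and possibly complementing $C$, all the labels of the $A_k$ lie outside $C$. Then $C^*\cap A_k=\emptyset$ for all $k$, by Lemma 4.1(3). Any point $\zeta_-$ inside $C$ will do. We apply Step 1 to this subsequence.

Let $\ell$ be a line from $\zeta_+$ to $\zeta_-$. Up to translation, there are finitely many possible restrictions of $\delta[K]$ to a cluster, independently of $k$. Each therefore has a finitely supported primitive within a word distance $r$ of the cluster, with $r$ independent of $k$.

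Far along either end of $\ell$, all the $A_k$ agree on the $(r+2)$-neighbourhood of $\ell$. Since the sequence increases, for large $k$ the sets $A_k$ and $A_l$ agree on this whole neighbourhood. For such $k$, the primitives miss $\ell$, while $[K]$ sums to $\pm1$ along $\ell$. Subtracting the primitives from $[K]$ gives a finitely supported cocycle with non-zero sum along a line, a contradiction. ∎

Let $\Lambda\subseteq Z$ consist of the labels of half-spaces whose walls contain the vertex $1$, together with the points $go_i$ for $|g|\le1$. This set is finite, and every cut point lies in $G\Lambda$. In particular, **there are only countably many cut points**. For $q\in Z$, put

$$H_q=\{x\in G:x^{-1}q\in\Lambda\}.$$

**Lemma 4.3.** *For every $\varepsilon>0$ there is $r$ such that every path that lies in some $H_q$ and avoids $B_r$ has diameter less than $\varepsilon$.*

*Proof.* Every component of every $H_q$ is a translate of one of finitely many graphs $H$, namely the components containing $1$ of the $H_q$ with $q\in\Lambda$. If $x,y\in H$ satisfy $x^{-1}q=y^{-1}q$, then $yx^{-1}$ preserves both $q$ and $H$. So the subgroup $P$ preserving both has finitely many orbits on $H$. Hence $P$ is finitely generated, and $H\subseteq PF$ for some finite $F$. Apply Lemma 3.5. ∎

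**Lemma 4.4.** *Let $q\in Z$, and let $A_k$ be subsets of $G$. Suppose that for every neighbourhood $V$ of $q$ there is a finite set $F$ such that, for all large $k$, we have $\operatorname{Fr}A_k\subseteq V$ and all vertices of $\partial A_k^*$ lie in $V\cup F$.*

*Then a subsequence of $A_k^*$ converges pointwise to a set $B$ pointed at $q$. Along this subsequence, each $\zeta\in Z\smallsetminus\{q\}$ eventually lies on the same side of $A_k$ as of $B$.*

*Proof.* Take any pointwise convergent subsequence. A fixed neighbourhood of $\zeta$ misses $\partial A_k^*$ for all large $k$. So these sets, and their limit, are constant on a fixed smaller neighbourhood of $\zeta$. Conclude using Lemma 4.1(1). ∎

It remains to show that a set with small frontier has a straightened wall $\partial A^*$ that stays uniformly close to that frontier. We first convert a stray vertex into a long path.

**Lemma 4.5.** *For all $\varepsilon>0$ and $r$, there is $r'$ with the following property. Suppose that $\operatorname{Fr}A$ lies within $\varepsilon/4$ of $w\in Z$, and that $\partial A^*$ has a vertex $y$ with $|y|\ge r'$ and $d(y,w)\ge\varepsilon$. Then $\partial A^*$ contains a path of diameter at least $\varepsilon/4$ that avoids $B_r$ and stays at distance at least $\varepsilon/2$ from $w$.*

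*Proof.* Enlarge $r$ so that the edges outside $B_r$ have length less than $\varepsilon/16$. Let $yy'$ be an edge of $\partial A^*$. Each of the two opposite majorities, at $y$ and at $y'$, includes a point close to $y$. So there is a line $\ell$ whose ends lie on opposite sides of $A$, and hence of $A^*$, and which is as close to $y$ as we like once $r'$ is large.

Delete from $\partial A^*$ the edges meeting $B_r$. By (X4), for a remaining component $E$ there are only finitely many possibilities for $\delta[E]$, independently of $A$. By (X2), they all have primitives in one fixed ball, which we take to contain $B_{r+1}$. For large $r'$, the line $\ell$ misses this ball and lies within $\varepsilon/8$ of $y$.

Consequently $[E]$ sums to zero along $\ell$ whenever $E$ is finite. The whole wall sums to $\pm1$, so some infinite component meets $\ell$. This component accumulates within $\varepsilon/4$ of $w$. Follow a path in it from $\ell$, stopping just before the distance to $w$ first drops below $\varepsilon/2$. ∎

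**Proposition 4.6.** *For every $\varepsilon>0$ there is $r'$ such that, if $\operatorname{Fr}A$ lies within $\varepsilon/4$ of $w\in Z$, then every vertex $y$ of $\partial A^*$ with $|y|\ge r'$ satisfies $d(y,w)<\varepsilon$.*

*Proof.* Choose radii $r_j$ large enough for Lemma 3.4, and for Lemma 4.3 with $\varepsilon_j/2$ in place of $\varepsilon$. Let $r_j'$ be given by Lemma 4.5 for $2\varepsilon_j$ and $r_j$.

Given $A$ and $w$, call a vertex $x$ of $\partial A^*$

- *$k$-tame* if, for every $j\le k$, each vertex $y$ of $\partial A^*$ with $|x^{-1}y|\ge r_j'$ satisfies $d_x(y,w)<2\varepsilon_j$;
- *$\eta$-remote* if $d_x(\zeta,w)<\eta$ for every $\zeta\in\operatorname{Fr}A$.

**Step 1: there are $k$ and $\eta$, independent of $A$ and $w$, such that every path in $\partial A^*$ consisting of $k$-tame, $\eta$-remote vertices lies in some $H_q$.**

Since $\Lambda$ is finite, there is $\theta>0$ with the following property. If $x,x'$ are adjacent, and $x^{-1}w$ and $x'^{-1}w$ are within $\theta$ of $q,q'\in\Lambda$ respectively, then $xq=x'q'$. So it suffices to choose $k$ and $\eta$ such that $x^{-1}w$ is within $\theta$ of $\Lambda$ for every $k$-tame, $\eta$-remote vertex $x$.

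If this is impossible, we may translate $x$ to $1$ and obtain pairs $(A_k,w_k)$ for which $1$ is $k$-tame and $(1/k)$-remote. Along a subsequence, $w_k\to q\notin\Lambda$, and all the walls $\partial A_k^*$ contain one edge from $1$ to a generator $g$.

Lemma 4.4 gives a set $B$ pointed at $q$. None of the points $o_i$ or $go_i$ equals $q$, so they eventually vote on $B$ exactly as they do on $A_k$. Thus the edge from $1$ to $g$ lies in $\partial B^*$. By Lemma 4.1(2), $B^*$ is a half-space with label $q$. Hence $q\in\Lambda$, a contradiction.

Fix such $k$ and $\eta$, with $\eta\le\varepsilon_k/2$, and drop them from the terminology.

**Step 2: every remote vertex $x$ that is not tame sends an arrow of level at most $k$ to a vertex of $\partial A^*$ that is not both remote and tame.**

Let tameness fail at level $j$. Apply Lemma 4.5 after translating by $x^{-1}$. We obtain a path in $\partial A^*$ of $d_x$-diameter at least $\varepsilon_j/2$, avoiding $xB_{r_j}$, all of whose vertices receive an arrow of level $j$ from $x$. By the choice of $r_j$, this path lies in no $H_q$. Now apply Step 1.

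**Step 3: descent.**

Given $\varepsilon$, take $r$ large in terms of $\varepsilon$, $k$ and $\eta$. Let $x$ be a vertex of $\partial A^*$ with $|x|\ge r$ and $d(x,w)\ge\varepsilon/2$. Let $z$ be any vertex of $\partial A^*$ reached from $x$ by a possibly empty sequence of arrows of level at most $k$.

Lemma 3.4(1) and (3.2) give $d(z,x)\le\rho(r)$. For large $r$, it follows that $d(z,w)\ge3\varepsilon/8$, and that $|z|$ is as large as we like. Every $\zeta\in\operatorname{Fr}A\cup\{w\}$ has $d(z,\zeta)\ge\varepsilon/8$. So Proposition 3.3 gives $d_z(\zeta,1)\le\rho(|z|)$. We may therefore choose $r$ so that every such $z$ is remote. We also require $r$ to satisfy Lemma 4.3 for $\varepsilon/4$.

Let $r'$ be given by Lemma 4.5 for $\varepsilon$ and $r$, and suppose that the proposition fails for this $r'$. Lemma 4.5 provides a path of vertices $x$ as above, of diameter at least $\varepsilon/4$. They are all remote. By Step 1 and Lemma 4.3, one of them is not tame.

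Step 2 now produces an infinite sequence of arrows through remote vertices that are not tame. All these vertices lie in $\partial A^*$ at distance at least $3\varepsilon/8$ from $w$. There are only finitely many such vertices, since $\operatorname{Fr}A^*$ lies within $\varepsilon/4$ of $w$. So the arrows contain a cycle, contrary to Lemma 3.4(2). ∎

## 5. Poincaré duality groups

*Proof of Theorem 1.2.* Suppose that $b_1^{(2)}(G)\ne0$, so that Sections 3 and 4 apply. Choose $\zeta_0,\zeta_1\in Z$ with $u(\zeta_i)=i$, and let $s$ be generic.

Delete from $\Sigma_s$ the edges meeting $B_k$, and let $E_1,\dots,E_m$ be the remaining components. By (X4), (X2) and (X1), there are functions $\phi_i\colon G\to R$ such that $\delta\phi_i-[E_i]$ is finitely supported. Each $\phi_i$ is constant near $\zeta_0$ and near $\zeta_1$.

By (X1), the difference $\sum_i\phi_i-1_{\{u>s\}}$ is constant outside a finite set. Hence $\phi_i(\zeta_0)\ne\phi_i(\zeta_1)$ for some $i$. Put $A_k=\{\phi_i=\phi_i(\zeta_0)\}$.

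The set $A_k$ separates $\zeta_0$ from $\zeta_1$. Its frontier is non-empty and lies in the closure of $E_i$. Thus $u=s$ on $\operatorname{Fr}A_k$, and $\operatorname{diam}(\operatorname{Fr}A_k)\to0$. Along a subsequence, the frontiers converge to a point $q$ with $u(q)=s$.

Proposition 4.6 verifies the hypothesis of Lemma 4.4. We obtain a set pointed at $q$ that separates $\zeta_0$ from $\zeta_1$, so $q$ is a cut point. There are uncountably many generic $s$, and they give distinct cut points. This contradicts Proposition 4.2. ∎

*Proof of Theorem 1.1 and Corollary 1.3.* A Poincaré duality group of dimension $n\ge3$ satisfies the hypotheses of Theorem 1.2, so $b_1^{(2)}(G)=0$. Twisting $\ell^pG$ by the orientation character gives an isomorphic module. Duality therefore yields

$$H_{n-1}(G;\ell^pG)\cong H^1(G;\ell^pG),\qquad b_{n-1}^{(2)}(G)=b_1^{(2)}(G).$$

The second identity proves the corollary. The first, together with Lemma 2.2, proves the theorem. ∎

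## 6. Dimension 3

Corollary 1.3 shows that all $\ell^2$-Betti numbers of a $3$-dimensional Poincaré duality group vanish. We finish by showing that such a group nevertheless has no spectral gap.

Take $R=\mathbb Z$, and let $\Delta=\delta\delta^*+\delta^*\delta$ act on the square-summable $1$-cochains of $X$. For an oriented Poincaré duality group of dimension $n\ge3$, the next result is a linear isoperimetric inequality for integral cycles in dimension $n-2$.

**Proposition 6.1.** *If $\Delta$ is invertible, then there is $\kappa$ such that every finitely supported integral $2$-coboundary $\gamma$ has a finitely supported integral primitive $c$ with $\|c\|_2\le\kappa\|\gamma\|_2$.*

*Proof.* Let $a$ be any finitely supported integral primitive of $\gamma$. Invertibility gives a constant $C$ and a decomposition $a=\delta\phi+f$, with $\phi\in\ell^2(G)$ real and $\|f\|_2\le C\|\gamma\|_2$. It also gives $\|v\|_2\le C\|\delta v\|_2$ for all $v\in\ell^2(G)$.

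Put $v=e^{2\pi i\phi}-1$. As $a$ is integral, $|\delta v|\le2\pi|f|$. Let $k(x)$ be an integer nearest to $\phi(x)$. Then $k$ is finitely supported, and $|\phi-k|\le|v|/4$. So

$$c=a-\delta k=f+\delta(\phi-k)$$

has the required properties. ∎

*Proof of Theorem 1.4.* Suppose that $\Delta$ is invertible. Passing to a subgroup of index at most two, we may assume that $G$ is oriented.

Duality is a chain homotopy equivalence given by finite matrices. As in [KK, Lemma 2.4], it transfers Proposition 6.1 to the integral $1$-cycles of $X$. Hence an embedded loop $\gamma$ bounds an integral chain $c$ with

$$\|c\|_1\le\|c\|_2^2\le\kappa'\operatorname{length}(\gamma).$$

Every integral $1$-cycle is a sum of embedded loops without cancellation. So $G$ satisfies a linear homological isoperimetric inequality in dimension $1$, and is hyperbolic by Gersten's theorem [G, Theorem 5.2].

Ferry, Lück and Weinberger [FLW] proved that, for a hyperbolic $3$-dimensional Poincaré duality group $G$, the product $BG\times T^2$ is homotopy equivalent to a closed smooth manifold $M$.

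Invertibility of $\Delta$ makes the unreduced $\ell^2$-homology and cohomology of $G$ vanish in degrees $0$ and $1$. By duality they vanish in all degrees, and the same is then true for $G\times\mathbb Z^2$. Thus zero is not in the spectrum of the Laplacian on the forms of $\widetilde M$; see [Lü, Chapter 12]. But $\widetilde M$ is uniformly contractible and has finite asymptotic dimension. Yu [Y, Section 7] proved that such a manifold has zero in the spectrum, a contradiction.

Finally, a sequence of unit cochains $a_i$ with $\Delta a_i\to0$ defines a non-zero harmonic $1$-cocycle in an ultrapower of the regular representation. This unitary representation has non-zero first cohomology, so $G$ does not have property (T), by the Delorme–Guichardet theorem. ∎
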